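# An exact solution of the isoperimetric problem in SO(n) for large n and intermediate volumes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding the sets of least perimeter in a compact Lie group is a basic problem behind the concentration of Haar measure. For the rotation group $SO(n)$, curvature bounds and Gaussian limit theorems are available, but they do not identify the minimizers. In this paper the problem is solved exactly for every volume strictly between $\Phi(-1)\approx0.159$ and $\Phi(1)\approx0.841$, provided $n$ is sufficiently large. Specifically, the minimizers are the sets $\{x:\langle a,xb\rangle<t\}$, where $a$ and $b$ are unit vectors. We also compute the isoperimetric profile to second order at every fixed volume, which shows that the two thresholds are sharp. The exact Cheeger constant of $SO(n)$ for large $n$ follows.

## 1. Introduction

The isoperimetric problem asks for the sets of least perimeter among those of a given volume. Among compact symmetric spaces, the answer is classical for spheres. It was found for $SO(3)=\mathbb{RP}^3$ by Ritoré and Ros (1992), and for all real projective spaces by Viana (2023). Barthe (2001) treated half volume in products of spheres. Memarian (2017) lists sharp isoperimetry on Lie groups as an open problem, and we know of no exact minimizer in $SO(n)$ for $n\ge5$.

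In the absence of a solution, applications have relied on the Ricci curvature comparison used by Gromov and Milman (1983). It gives the correct order in $n$. More recently, Gaussian limits in Gromov's topology were established for Stiefel manifolds by Shioya and Takatsu (2015), and for the classical groups by Cacciatori, Shioya, Ursino and Yokota (2026).

Such limits cannot select a minimizer. At a fixed volume, all the half-spaces $\{\operatorname{tr}(Ux^T)<t\}$ have the same perimeter to leading order, whatever the matrix $U$. They differ only at relative order $1/n$.

Our aim is to resolve this degeneracy and then to remove the error term altogether. The main tool is a version for hypersurfaces of the integral formula of Matsushima (1962). It bounds the curvature of a boundary from below, while stability bounds it from above. At intermediate volumes, the two bounds force a minimizer to depend on a single column of the matrix, up to a change of basis.

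Section 2 collects background material. Section 3 states the two curvature bounds and their first consequences. The main theorem is proved in Section 4 and applied in Section 5, and Section 6 describes what remains open. The lemmas are proved in the Appendix.

## 2. Background

### 2.1 The rotation group

Let $\mu$ be the Haar probability measure on $G=SO(n)$, and let $\mathfrak g$ be the space of skew-symmetric matrices. For matrices, and for endomorphisms of $\mathfrak g$, we write $\langle X,Y\rangle=\operatorname{tr}XY^T$ and $|X|^2=\langle X,X\rangle$. Throughout, $n$ is large and constants are independent of $n$.

We identify $e\in\mathfrak g$ with the vector field $\partial_eu(x)=\frac d{dt}u(x\exp 2te)|_{t=0}$ and give it length $|e|$. Lengths are thus half of the usual Hilbert–Schmidt lengths. In this metric,
$$\nabla_ab=[a,b],\qquad R(a,b)c=-[[a,b],c],\qquad \operatorname{Ric}=\rho:=n-2 .$$
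The first positive eigenvalue of $-\Delta$ is $\lambda=2(n-1)$, with orthonormal eigenbasis $\sqrt n\,x_{ij}$. The next eigenvalue is $4(n-2)$. Sums over an orthonormal basis of $\mathfrak g$ are evaluated with
$$\sum_e eXe=\tfrac12\big(X^T-(\operatorname{tr}X)\,\mathrm{Id}\big).\tag{1}$$

### 2.2 Minimizers and their variations

Let $P(E)$ be the perimeter of $E$ divided by the volume of $G$. The profile $I(v)=\min\{P(E):\mu(E)=v\}$ is concave and symmetric about $1/2$ (Bavard and Pansu, 1986; Bayle and Rosales, 2005). We also use the barycenter $B(E)=\sqrt n\int_Ex\,d\mu$, which satisfies $|B|\le1$.

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. We always write $v=\Phi(z)$ and $J(v)=\varphi(z)$. For a function $w(z)$,
$$\frac d{dv}(Jw)=w'-zw,\qquad \frac{d^2}{dv^2}(Jw)=-\frac{w+zw'-w''}{J}.\tag{2}$$

Two kinds of minimizers will appear. An *isoperimetric region* attains $I(v)$. A *penalized minimizer* minimizes $P(E)-F(\mu(E),B(E))$, for a smooth $F$, among sets with volume in an open interval.

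In both cases the boundary is a smooth hypersurface $\Sigma$, apart from a closed set of codimension at least 8 in $G$ (Morgan, 2003; Maggi, 2012). There are cutoffs $0\le\chi_k\le1$, compactly supported in $\Sigma$, with $\chi_k\to1$ and $\int|\nabla\chi_k|^2\to0$ (Sternberg and Zumbrun, 1999; Bayle and Rosales, 2005). Hence $\int_\Sigma\operatorname{div}X=0$ for every tangent field $X\in L^2$ with integrable divergence.

An overline denotes the average over $\Sigma$. Let $\xi:\Sigma\to\mathfrak g$ be the outer unit normal, $(e_i)$ an orthonormal tangent frame, and $\partial_i=\partial_{e_i}$. Let $A$ be the shape operator, extended by $A\xi=0$, and put
$$H=\operatorname{tr}A,\qquad V=|A|^2+\rho .$$
Differentiating matrices entrywise along $\Sigma$, we have
$$\partial_i\xi=Ae_i+[\xi,e_i],\qquad|\nabla\xi|^2=V,\qquad \Delta_\Sigma x=-\lambda x-4x\xi^2-H\partial_\xi x .\tag{3}$$
The divergence theorem in $E$ gives
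$$\sqrt n\,\overline{\partial_\xi x}=-\lambda B/P.\tag{4}$$

For an isoperimetric region, $H$ is constant and is a supergradient of $I$ at $v$. Since left-invariant fields are Killing, $\Delta_\Sigma\xi=-V\xi$. Every bounded function $f$ of finite energy with $\bar f=0$ satisfies the stability inequality
$$\overline{Vf^2}\le\overline{|\nabla f|^2}.\tag{5}$$

For a penalized minimizer, $H=\partial_vF+\sqrt n\langle\partial_BF,x\rangle$. The second variation with normal speed $f$ gives
$$\overline{|\nabla f|^2-(V+\partial_\xi H)f^2}\ \ge\ P\,D^2F\big[(\bar f,\sqrt n\,\overline{xf})\big].$$
Taking $f=\chi_k$ and using (4), we obtain
$$\bar V\le-P\,\frac{d^2}{ds^2}\Big|_{s=0}F(v+s,B_s)\tag{6}$$
for any curve with $B_0=B$, $\dot B_0=\sqrt n\,\bar x$ and $\ddot B_0=-\lambda B/P^2$.

### 2.3 The sets coming from the sphere

For a unit vector $b$, the map $x\mapsto xb$ is a Riemannian submersion onto the sphere with the metric of radius $1/\sqrt2$. Taking preimages preserves normalized volume and perimeter. By the spherical isoperimetric theorem, the only optimal preimages are the *caps* $\{\langle a,xb\rangle<t\}$ with $|a|=1$.

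The variable $s=\sqrt{n-1}\arcsin\langle a,xb\rangle$ has density
$$\varphi(s)\Big(1-\frac{s^4-6s^2+3}{12n}+O(n^{-2})\Big)$$
on bounded sets. A cap of volume $v$ therefore has perimeter
$$I_{\rm cap}(v)=\sqrt\lambda\,J(v)\Big(1+\frac{z^2-1}{4n}+O(n^{-2})\Big),\tag{7}$$
locally uniformly in $z$.

## 3. Curvature Bounds and Almost Optimal Sets

### 3.1 A lower bound for the curvature

For a symmetric matrix $Y$, let $\widehat Ye=Ye+eY$. For a symmetric endomorphism $A$ of $\mathfrak g$, let $Z(A)=\sum_ee^T(Ae)$, which is a symmetric matrix. Then $\langle A,\widehat Y\rangle=2\langle Z(A),Y\rangle$, and (1) gives $2Z(\widehat Y)=\rho Y+(\operatorname{tr}Y)\mathrm{Id}$. So $A$ splits orthogonally as $\widehat Y+K$ with $Z(K)=0$, and
$$2|Z(A)|^2=\frac\rho2|\widehat Y|^2+\frac{(\operatorname{tr}A)^2}{n-1},\qquad \|\widehat Y\|_{\rm op}\le\frac{2|\widehat Y|}{\sqrt\rho}.\tag{8}$$

On $\Sigma$ we apply this splitting to a modified shape operator:
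$$\tilde A:=A+\frac H\rho\,\xi\otimes\xi=\widehat Y+K .$$
Define
$$\sigma=\tfrac12-\operatorname{tr}\xi^4\in[0,\tfrac12],\qquad D=\overline{|K|^2},\qquad \mathcal X=\overline{V-2\rho-H^2/\rho}.$$
All three quantities vanish for caps.

**Lemma 1.** *For a minimizer of either kind,*
$$\frac{\rho-1}2\,\mathcal X=\frac\rho2D+\overline{(V-H^2)\sigma}+O\Big(D+\tfrac1n\overline{(V+H^2)\sigma}+\overline{|H||K|\sqrt\sigma}+\sup|\nabla H|\Big).\tag{9}$$
*If $|H|\le C\sqrt n$, $|\nabla H|\le C$ and $\bar V\le2n+C$, then also*
$$D=O(1),\qquad\bar V=2n+O(1),\qquad\overline{V\sigma}=2n\bar\sigma+O(\sqrt n).\tag{10}$$

### 3.2 An upper bound for the curvature

Given a unit vector $b$, set
$$\pi=\mathrm{Id}-bb^T,\qquad\xi'=\pi\xi\pi,\qquad\varepsilon=|\xi'|^2 .$$
The fields $\pi e\pi$ span the tangent spaces of the connected fibers of $x\mapsto xb$. Thus $\varepsilon\equiv0$ exactly when $E$ is a preimage under this map, up to a null set.

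**Lemma 2.** *For an isoperimetric region with $|H|\le C\sqrt n$, and for every $b$,*
$$\mathcal X\le\big(2-H^2/\rho+O(n^{-1/2})\big)\,\bar\varepsilon .$$

### 3.3 Almost optimal sets

The first consequence of Lemma 1 holds at every volume.

**Lemma 3.** *There is a constant $c$ such that, for all $v\in(0,1)$,*
$$I(v)\ge\sqrt{2\rho}\,J(v)\big(1-c(2+z^2)/n^2\big).$$

Together with (7), this gives $I/\sqrt\lambda\to J$. To distinguish between sets that attain this limit, we use
$$\theta(E)=\operatorname{tr}\big((BB^T)^2\big)/J(v)^4 .$$

**Lemma 4.** *Consider minimizers of either kind, with $n\to\infty$, $z$ bounded and $P\le(1+o(1))\sqrt\lambda J$. Then $|B|=J+o(1)$. With $U=-B/|B|$ and $M=x^TU$,*
$$\overline{\big|\xi-(M-M^T)/\sqrt2\big|^2}\to0,\qquad \theta=\operatorname{tr}\big((UU^T)^2\big)+o(1)=1-2\bar\sigma+o(1).$$

*Remark:* In particular $\theta\le1+o(1)$, with asymptotic equality only when $U$ is close to a matrix of rank one.

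## 4. The Isoperimetric Regions

Two more estimates are needed. The first describes how the perimeter depends on $\theta$.

**Lemma 5.** *Uniformly over all sets $E$ for which $z$ lies in a fixed bounded interval,*
$$P(E)\ge\sqrt\lambda\,J(v)\Big(1+\frac{\theta(E)(z^2-1)-o(1)}{4n}\Big).$$

The second has an error proportional to the deviation from a cap. This is what leads to an exact result.

**Lemma 6.** *Consider isoperimetric regions with $n\to\infty$ and $|H|\le C\sqrt n$. Choose $b$ to minimize $\bar\varepsilon$, and suppose that $\bar\varepsilon\to0$. Then, with $\mathcal E=\bar\varepsilon+D$,*
$$\overline{V\sigma}=2n\bar\varepsilon+o(n)\,\mathcal E,\qquad\bar\sigma\le\bar\varepsilon .$$

Our main result is the following.

**Theorem 7.** *(a) For every $z_*<1$ there is an $n_0$ with the following property. If $n\ge n_0$ and $\Phi(-z_*)\le v\le\Phi(z_*)$, then the isoperimetric regions of volume $v$ in $SO(n)$ are, up to null sets, exactly the caps*
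$$\{x:\langle a,xb\rangle<t\},\qquad |a|=|b|=1,$$
*of that volume.*

*(b) For every fixed $v\in(0,1)$,*
$$I(v)=\sqrt\lambda\,J(v)\Big(1-\frac{(1-z^2)_+}{4n}+o(1/n)\Big).$$

*Remarks:*

i) By (b) and (7), caps are not optimal when $|z|>1$ and $n$ is large. The thresholds $\Phi(\pm1)$ in (a) are therefore sharp.

ii) In $SO(3)$, caps are solid tori around closed geodesics. These are the minimizers found by Ritoré and Ros (1992) at intermediate volumes.

*Proof of Theorem 7.* (a) It suffices to consider isoperimetric regions along a sequence $n\to\infty$ with $|z|\le z_*$, and to show that they are eventually caps.

Since $P\le I_{\rm cap}$, equation (7) and Lemma 5 give $(1-\theta)(1-z^2)\le o(1)$. By Lemma 4, $\theta\to1$, so $U=a_0b_0^T+o(1)$ for unit vectors $a_0,b_0$. The same lemma shows that $\bar\varepsilon\to0$ for $b=b_0$. This remains true for the minimizing $b$, which we now fix.

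The concave functions $I/\sqrt\lambda$ converge to $J$, so $H/\sqrt\lambda=-z+o(1)$. Thus $H^2=2nz^2+o(n)$. By Lemma 6, the error term in (9) is $O(\sqrt n\,\mathcal E)$, and
$$\mathcal X\ge D+4(1-z^2)\bar\varepsilon-o(1)\,\mathcal E .$$
On the other hand, Lemma 2 gives
$$\mathcal X\le2(1-z^2)\bar\varepsilon+o(1)\,\mathcal E .$$
Hence $D+2(1-z_*^2)\bar\varepsilon\le o(1)(D+\bar\varepsilon)$, which forces $\bar\varepsilon=0$ for large $n$. The region is then a preimage under $x\mapsto xb$, and it is a cap by Section 2.3. Minimizers exist, and all caps of a given volume are congruent, so all of them are minimizers.

(b) The lower bound follows from Lemma 5, since $0\le\theta\le1+o(1)$ for isoperimetric regions. For $|z|\le1$, the upper bound is (7).

For $|z|>1$, let $f=\operatorname{tr}x$. Its distribution function converges uniformly to $\Phi$ faster than any power of $n$ (Johansson, 1997; Courteaut and Johansson, 2024), and $\int f^2d\mu=1$. Put $h=n^{-2}$, $S=\{z<f<z+h\}$ and $g=\min((f-z)_+,h)$. Then
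$$\Big(\int_S|\nabla f|\,d\mu\Big)^2\le\mu(S)\int\langle\nabla f,\nabla g\rangle\,d\mu=\lambda\,\mu(S)\int fg\,d\mu=\lambda h^2\varphi(z)^2(1+O(h)).$$
By the coarea formula, some set $\{f<t\}$ has volume $v+O(h)$ and perimeter at most $\sqrt\lambda J(v)(1+O(h))$. Concavity of $I$ gives the same bound for $I(v)$. ∎

## 5. Applications

### 5.1 The Cheeger constant

By concavity and symmetry, the Cheeger constant $\inf_EP(E)/\min(\mu(E),1-\mu(E))$ equals $2I(1/2)$. Theorem 7(a) at $v=1/2$ gives its value.

**Corollary 8.** *For all sufficiently large $n$, the Cheeger constant of $SO(n)$ with the Hilbert–Schmidt metric is*
$$\sqrt{\frac2\pi}\;\frac{\Gamma(n/2)}{\Gamma((n-1)/2)} .$$
*Up to isometry, $\{x_{11}=0\}$ is the unique hypersurface of least area that bisects the group.*

This constant is asymptotic to $\sqrt{n/\pi}$, whereas Ricci comparison gives a lower bound asymptotic to $\sqrt{n/(2\pi)}$.

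### 5.2 Stiefel manifolds

Give $SO(n)/SO(n-k)$ the quotient metric. The submersions $SO(n)\to SO(n)/SO(n-k)\to S^{n-1}$ place its profile between $I$ and $I_{\rm cap}$.

**Corollary 9.** *For $n$ and $v$ as in Theorem 7(a), and for every $1\le k<n$, the profile of $SO(n)/SO(n-k)$ equals $I_{\rm cap}(v)$.*

## 6. Discussion

We have determined the isoperimetric regions of $SO(n)$ for large $n$ when $|z|<1$, and have shown that the solution changes at $|z|=1$. The proof does not give an explicit $n_0$.

For $|z|>1$, Lemma 5 and Theorem 7(b) imply $\theta\to0$. The barycenter of a minimizer is then spread over an unbounded number of singular values. We have not found the exact minimizers in this range. Sets invariant under conjugation are natural candidates.

## Appendix. Proofs of the lemmas

### Proof of Lemma 1

We have $\bar V<\infty$, by (6) for penalized minimizers and by the first paragraph of the proof of Lemma 2 for isoperimetric regions. This justifies the integrations below. Write $\tau=\operatorname{tr}\xi^4=\frac12-\sigma$.

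*Algebra.* Let $Q(A)=\sum_{i,j}\langle[e_i,e_j],[Ae_i,Ae_j]\rangle$. Let $A_4$ be the total antisymmetrization of the tensor $A_{pqrs}=\sum_ee_{pq}(Ae)_{rs}$. Expanding the commutators gives
$$Q(A)=2|Z(A)|^2+2\sum A_{pqrs}A_{qrps}=2|Z(A)|^2-|A|^2+3|A_4|^2.\tag{11}$$
We have $(\widehat Y)_4=0$ and $3|(\xi\otimes\xi)_4|^2=2\sigma$. Hence $|A_4|^2=O(|K|^2+H^2\sigma/n^2)$.

Define endomorphisms of $\mathfrak g$ by
$$Se=-\xi e\xi,\qquad T=\widehat{\xi^T\xi}+S,\qquad S'=S-\tfrac12\xi\otimes\xi .$$
Here $T$ is the derivative of $\xi\mapsto-\xi^3$, and $R_\xi:=R(\cdot,\xi)\xi=T-3S$. Formula (1) gives
$$Z(S')=0,\qquad|S'|^2=\tfrac32\sigma,\qquad\langle S'\xi,\xi\rangle=-\sigma,\qquad|R_\xi|^2=\tfrac\rho2-(n-8)\sigma .$$
It also gives $\sum_e\langle Se,YeY\rangle=\frac12\langle\xi,Y\xi Y\rangle$. Thus $S'$ is orthogonal to both $\widehat Y$ and $\widehat Y^2$. Using $A\xi=0$, (8) and $|\tilde A|^2\le2|A|^2$, we get
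$$\langle S,A\rangle=\langle S',K\rangle+H\sigma/\rho,\qquad\langle S,A^2\rangle=O\big(|K|^2+(V+H^2)\sigma/n\big).\tag{12}$$
Finally, (8) applied to $\tilde A$ reads
$$2|Z(A)|^2=\frac\rho2\big(|A|^2-|K|^2\big)+\frac{H^2}{2\rho}+\frac{(n-1-2\tau)H^2}{\rho^2}-\frac{2H}\rho\langle T-S,A\rangle.\tag{13}$$

*Divergences.* Consider the one-form $\alpha(e)=\sum_j\langle R(e,e_j)Ae_j,\xi\rangle$. It satisfies $|\alpha|\le2\sqrt\rho\,|A|$. Since $R$ is parallel, the divergence of $\alpha$ has three contributions:

- Differentiating $\xi$ gives $Q(A)$.
- The normal parts of the derivatives of the frame give $\langle R_\xi,A^2-HA\rangle$.
- Differentiating $A$ and using the Codazzi equation gives $-\frac12\sum_{i,j}|R(e_i,e_j)\xi|^2=|R_\xi|^2-\rho^2/2$.

Therefore
$$\operatorname{div}\alpha=Q(A)+\langle R_\xi,A^2-HA\rangle+|R_\xi|^2-\rho^2/2.\tag{14}$$
Next let $X=-\xi^3-\tau\xi$, a bounded tangent field. Since $G$ is Einstein, $\operatorname{div}A=\nabla H$. Hence
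$$\operatorname{div}(HX)=H\langle T,A\rangle-H^2\tau+\langle\nabla H,X\rangle,$$
$$\operatorname{div}(AX)=\langle T,A^2\rangle-\tau|A|^2+\langle\nabla H,X\rangle .$$
Under the average we may thus replace $H\langle T,A\rangle$ by $H^2\tau$, and $\langle T,A^2\rangle$ by $\tau|A|^2$. Average (14) and insert (11)–(13). Up to the error in (9), the average of
$$\frac{\rho-1}2\Big(|A|^2-\rho-\frac{H^2}\rho\Big)-\frac\rho2|K|^2-\big(|A|^2+\rho-H^2\big)\sigma$$
vanishes. This is (9).

Under the additional hypotheses, (9) gives $D=O(1)$ and $\mathcal X=O(1)$. By (8), $|\nabla\sigma|\le4\|A\|_{\rm op}$ is bounded in mean square, so $\overline{\alpha(\nabla\sigma)}=O(n)$. Also, $\operatorname{div}\alpha=\frac\rho2(|A|^2-\rho)$ up to a term of mean absolute value $O(n^{3/2})$. Multiplying by $\sigma$ and integrating by parts gives $\overline{\sigma(|A|^2-\rho)}=O(\sqrt n)$. This proves (10). ∎

### Proof of Lemma 2

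We follow the conformal method of Hersch (1970) and El Soufi and Ilias (1992). The image of the area measure of $\Sigma$ under $y=xb$ has no atoms. By Hersch's lemma, there is a Möbius transformation $\gamma$ of the unit sphere with $\overline{\gamma(y)}=0$. Applying (5) to its components gives $\bar V\le\overline{|\nabla_\Sigma\gamma(y)|^2}<\infty$.

Put $\zeta=\xi b$ and $\psi=\xi'\zeta$. Then
$$|\zeta|^2=\tfrac12(1-\varepsilon),\qquad\xi^2b=-|\zeta|^2b+\psi,\qquad|\nabla_\Sigma y|^2=2\rho+2\varepsilon .\tag{15}$$
The squared conformal factor of $\gamma$ is $(1-|p|^2)/(1-f)^2$, where $f=\langle p,y\rangle$ and $|p|<1$. Let $u=\log(1-f)$. Since $|\nabla f|^2=2(|p|^2-f^2)$, this factor equals
$$1+\frac{2f}{1-f}-\frac12|\nabla u|^2 .$$
The vector $k=\psi b^T-b\psi^T$ is tangent to $\Sigma$, and $|k|^2\le\varepsilon/2$. Write $u_\xi=\partial_\xi u$. By (3) and (15),
$$\Delta_\Sigma u=\frac{(2\rho+2\varepsilon)f}{1-f}-2\partial_ku-Hu_\xi-|\nabla_\Sigma u|^2 .$$
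This has mean zero, and so
$$\bar V\le2\rho+2\bar\varepsilon+\overline{4\partial_ku+2Hu_\xi-\rho u_\xi^2-(\rho-2)|\nabla_\Sigma u|^2}.$$

We have $4\partial_ku\le\sqrt n\,|\nabla_\Sigma u|^2+2\varepsilon/\sqrt n$. Since $\nabla u$ is orthogonal to $\xi'$, we also have $(1-\varepsilon)|\nabla_\Sigma u|^2\ge\varepsilon u_\xi^2$. Maximizing over $u_\xi$ bounds the last integrand by
$$\frac{2\varepsilon}{\sqrt n}+\frac{H^2(1-\varepsilon)}{\rho-(2+\sqrt n)\varepsilon}=\frac{H^2}\rho(1-\varepsilon)+O(\varepsilon/\sqrt n).\qquad∎$$

### Proof of Lemma 3

Suppose $H$ is constant. In (9), absorb the term $|H||K|\sqrt\sigma$ by Young's inequality and use $\sigma\le\frac12$. This gives
$$\bar V\ge2\rho-CH^2/n^2 .$$

Let $w=1-c(2+z^2)/n^2$ with $c>C$, and let $F=\sqrt{2\rho}\,Jw$, which vanishes at $v=0$ and $v=1$. If the lemma fails, $P-F$ has a negative minimum, at which $w>0$. By (2), $H^2=F'(v)^2\le2\rho z^2$ and $-F''\le\sqrt{2\rho}/J$. Now (6) gives
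$$2\rho(1-Cz^2/n^2)\le\bar V\le2\rho w,$$
a contradiction. ∎

### Proof of Lemma 4

*Step 1: $E$ is close to a half-space.* We use the functional of Bobkov (1997) along the heat flow, following Bakry and Ledoux (1996), Carlen and Kerce (2001) and Mossel and Neeman (2015). In this step only, rescale the metric so that $\lambda=1$. The Ricci constant becomes $r=\frac12+O(1/n)$, and integrals are taken against $\mu$.

For a smooth function $h$ on $G$, split $\nabla^2h=\widehat Y_h+K_h$. The computation of (14), with $\nabla h$ in place of $\xi$ and without the frame terms, combines with (8) and (11) to give
$$|\widehat Y_h|^2=r|\nabla h|^2+\operatorname{div}\beta+O\big(|\nabla^2h|^2/n+(\Delta h)^2/n^2\big),\tag{16}$$
where $|\beta|\le Cn^{-1/2}|\nabla^2h||\nabla h|$.

Let $f_t=e^{t\Delta}1_E$ and $h=\Phi^{-1}(f_t)$, so that $\partial_th=\Delta h-h|\nabla h|^2$. Nonnegative Ricci curvature implies
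$$|\nabla h|\le(2t)^{-1/2},\qquad\|\nabla f_t\|_1\le P,\qquad\|f_t-1_E\|_1\le C\sqrt t\,P$$
(Ledoux, 1994; Bakry and Ledoux, 1996). Fix $0<t_0<t_1$. On $[t_0,t_1]$, the Poincaré inequality and $\int\Phi(h)=v$ bound $\|h\|_2$. Testing the equation against $\Delta h$ then bounds $\int_{t_0}^{t_1}\|\Delta h\|_2^2\,dt$. By Bochner's formula, $\|\nabla^2h\|_2\le\|\Delta h\|_2$.

Let $W=(1+|\nabla h|^2)^{1/2}$ and $\mathcal B(t)=\int\varphi(h)W$. Bochner's formula also gives
$$\mathcal B'=-\int\frac{\varphi(h)}W\Big(|\nabla^2h|^2-\frac{|\nabla^2h\,\nabla h|^2}{W^2}-(1-r)|\nabla h|^2\Big).$$
In particular $\mathcal B'\le\mathcal B$, so $\mathcal B(t_0)\le e^{t_0}P$. On $[t_0,t_1]$, use the operator bound in (8), insert (16) and integrate by parts. The result is
$$\mathcal B(t_1)+\int_{t_0}^{t_1}\!\!\int\frac{\varphi(h)|K_h|^2}{W^3}\le e^{t_0}P+o(1).$$
As $t_1\to\infty$, $\mathcal B(t_1)\ge\int J(f_{t_1})\to J(v)$, uniformly in $n$. Since $t_0$ and $t_1$ are arbitrary, $\int_s^{2s}\!\int\varphi(h)|K_h|^2\to0$ for every fixed $s>0$.

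Choose $t\in[s,2s]$ at which $\int\varphi(h)|K_h|^2\to0$ and $\|\Delta h\|_2$ is bounded. Then $K_h$ tends to zero in measure and is bounded in $L^2$. Hence $\|K_h\|_{4/3}\to0$.

Let $u$ be the projection of $h$ onto the eigenvalues in $[3/2,\Lambda]$, with $\Lambda$ fixed. Left-invariant derivatives commute with $\Delta$, so hypercontractivity (Bakry and Émery, 1985) bounds $\|\nabla^2u\|_4$. Integrating and polarizing (16) and Bochner's formula, we find
$$o(1)=\int\langle K_h,K_u\rangle=\int\Delta h\,\Delta u-2r\int\langle\nabla h,\nabla u\rangle+o(1)\ge\tfrac34\|u\|_2^2+o(1).$$
The part of $h$ above $\Lambda$ has squared norm at most $1/(2s\Lambda)$. Therefore $\|h-\ell\|_2\to0$ for affine functions $\ell$ of $x$, and
$$\mu(E\,\triangle\,\{\ell>0\})\le2\|1_E-\Phi(\ell)\|_1\le C\sqrt s+o(1).$$
As $s$ is arbitrary, $E$ differs from a half-space by a set of measure $o(1)$.

*Step 2: the barycenter and the normal.* Return to the original metric. For any $U$ with $|U|=1$, put
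$$f=\langle U,x\rangle,\qquad M=x^TU,\qquad\xi_0=\frac{M-M^T}{\sqrt2},\qquad g=|\operatorname{tr}M^2|+|M^2|.$$
Then $\nabla f=\sqrt2\,\xi_0$ and $|\xi_0|^2=1-\operatorname{tr}M^2$. Both $\operatorname{tr}M^2$ and $|M^2|^2$ have Haar mean $1/n$, and $\operatorname{tr}M^2$ and $g$ are $O(1)$-Lipschitz. By the Poincaré inequality, $\int g^2d\mu=O(1/n)$.

It follows that $|\nabla(\sqrt nf)|^2/\lambda\to1$ in $L^2$. Stein's method for eigenfunctions (Meckes, 2009) shows that $\sqrt nf$ is asymptotically standard normal, uniformly in $U$. Thus every set has $|B|\le J+o(1)$, and Step 1 gives $|B|=J+o(1)$.

Now take $U=-B/|B|$ and $\chi=(1-g)_+$. Then
$$\sqrt2\,P\;\overline{\chi\langle\xi,\xi_0\rangle}=\int_E\big(\chi\Delta f+\langle\nabla\chi,\nabla f\rangle\big)d\mu=\lambda|B|/\sqrt n+O(1).$$
So $\overline{\chi\langle\xi,\xi_0\rangle}\ge1-o(1)$, while $\chi|\xi_0|\le\sqrt\chi$. Consequently the bounded functions $g$ and $\xi-\xi_0$ tend to zero in mean square on $\Sigma$. Finally, $\operatorname{tr}\xi_0^4=\frac12\operatorname{tr}((UU^T)^2)+O(g)$, which gives the formula for $\bar\sigma$. ∎

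### Proof of Lemma 5

We penalize by a function of the barycenter, an idea of Barchiesi, Brancolini and Julin (2017). Fix $\eta>0$ and set
$$\omega=\tfrac14\theta(z^2-1)-\eta(4+z^4),\qquad F(v,B)=\sqrt\lambda\,J(v)(1+\omega/n).$$
Take any $z_0$ large enough that $z_0^2/4-\eta z_0^4<-2$. It suffices to show that $P\ge F$ for $|z|\le z_0$ and large $n$.

Suppose that $P-F$ has a negative minimum on this range for infinitely many $n$. Lemma 3 gives $\omega\ge-1$ at the minimum. Every set in this range has $\theta\le1+o(1)$, by the bound $|B|\le J+o(1)$ above. Hence $|z|<z_0$, and we have a penalized minimizer with $P=\sqrt\lambda J(1+O(1/n))$.

Since $|\langle BB^TB,x\rangle|\le|B|^3$, the equation for $H$ gives $H=-\sqrt\lambda\,z+O(1)$ and $|\nabla H|=O(1)$. Averaging the last equation in (3) and using (4), we obtain
$$\sqrt n\,\bar x=\frac{J'}JB+o(1),\qquad-\frac{\lambda B}{P^2}=\frac{J''}JB+o(1).$$
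The part of $PF$ that depends on $B$ has bounded derivatives. So, at a cost of $o(1)$, we may use the curve $B_s=BJ(v+s)/J(v)$ in (6). Along this curve $\theta$ is constant. By (2) and $P<F$,
$$\bar V\le\lambda+2(2\omega+z\omega'-\omega'')+o(1)\le\lambda+2\theta(z^2-1)-4\eta+o(1).$$
In particular, (10) applies. With (9) and Lemma 4, it gives
$$\bar V\ge2\rho+2z^2+4(1-z^2)\bar\sigma-o(1)=\lambda+2\theta(z^2-1)-o(1).$$
These two bounds contradict each other. ∎

### Proof of Lemma 6

By Lemma 2, (10) applies, so $\bar V=2n+O(1)$ and $\mathcal E=O(1)$. Keep $\zeta=\xi b$ and $\psi=\xi'\zeta$. Squaring $\xi=\zeta b^T-b\zeta^T+\xi'$ gives $\operatorname{tr}\xi^4=2|\zeta|^4+4|\psi|^2+\operatorname{tr}\xi'^4$. Thus
$$\varepsilon-\varepsilon^2-4|\psi|^2\le\sigma\le\varepsilon .\tag{17}$$
We estimate the three terms on the left with weight $V$.

*Step 1: $\sqrt\varepsilon$ is almost constant.* Put $L=Y+\xi$. By (3), for skew $q=\pi q\pi$,
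$$\langle\partial_i\xi',q\rangle=\langle e_i,L^Tq+qL+Kq\rangle .$$
Hence $|\nabla\sqrt\varepsilon|\le2|\pi L|+|K|$. Now let $q$ run over an orthonormal basis of such matrices. Formula (1) in dimension $n-1$ gives $\sum_q|L^Tq+qL|^2\ge(n-3)|\pi L|^2$. The components along $\xi$ contribute at most $4|\pi L|^2$ to this sum. Therefore
$$\sqrt{n-7}\,|\pi L|\le|\nabla\xi'|+|K| .$$
Also, $\Delta_\Sigma\xi'=-V\xi'$ gives $\overline{|\nabla\xi'|^2}=\overline{V\varepsilon}$.

Write $\sqrt\varepsilon=m+d$, where $m$ is constant and $\bar d=0$. By (5), $\overline{Vd^2}\le C(\overline{V\varepsilon}/n+D)$. Since $\varepsilon\le2m^2+2d^2$ and $m^2\le\bar\varepsilon$, this implies $\overline{Vd^2}\le C\mathcal E$. Cauchy–Schwarz and $V\ge\rho$ now yield
$$\overline{V\varepsilon}=2n\bar\varepsilon+O(\sqrt n\,\mathcal E),\qquad\overline{V\varepsilon^2}\le2m^2\,\overline{V\varepsilon}+C\mathcal E=o(n)\,\mathcal E .\tag{18}$$
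In particular, $\overline{|\nabla\xi'|^2}=o(n)$.

*Step 2: the derivative of $\zeta$.* Define $r_i=\partial_i\zeta+2e_i\zeta$. By (1) and (3), the matrix $\sum_ie_i^T\partial_i\xi$ equals $Z(A)-\frac\rho2\xi$. Comparing its bilinear form on $(b,\zeta)$ and on $(\zeta,b)$ gives
$$\sum_i\langle\partial_i\zeta,e_i\zeta\rangle=-\rho|\zeta|^2+\sum_i\langle(\partial_i\xi')\zeta,e_ib\rangle .$$
Moreover,
$$V=2|\nabla\zeta|^2+|\nabla\xi'|^2,\qquad4\sum_i|e_i\zeta|^2=n(1-\varepsilon)+O(1).\tag{19}$$
Expanding the square, we conclude that $\overline{\sum_i|r_i|^2}\le n+n-2n+o(n)=o(n)$.

Define $\kappa>0$ by
$$\kappa^2=\varepsilon+\frac1n\Big(1+|\nabla\xi'|^2+\sum_i|r_i|^2\Big).$$
Then $\overline{\kappa^2}\to0$ and $\kappa^2\le CV/n$. It follows that
$$\overline{\kappa^2\varepsilon}\le2m^2\,\overline{\kappa^2}+C\,\overline{Vd^2}/n=o(1)\,\mathcal E .$$
Call a function *negligible* if its absolute value is at most
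$$C\kappa\sqrt{n\varepsilon}\,\big(\sqrt{V\varepsilon}+|\nabla\xi'|\big).$$
By Cauchy–Schwarz and (18), its mean is $o(n)\mathcal E$. By (19), $|\sqrt V-\sqrt{2n}|\le C\kappa\sqrt n$, so $(V-2n)|\psi|^2$ is negligible.

*Step 3: $\psi$ is of lower order.* We have $\Delta_\Sigma\psi=-2V\psi+2\sum_i(\partial_i\xi')\partial_i\zeta$. Testing against $\psi$ and dropping negligible terms gives
$$\overline{|\nabla\psi|^2}=4n\,\overline{|\psi|^2}-4\sum_i\overline{\langle(\partial_i\xi')\psi,e_i\zeta\rangle}+o(n)\,\mathcal E .\tag{20}$$
To evaluate the sum, let $y=\xi'\psi$ and $X=\frac12(y\zeta^T-\zeta y^T)$. The tangential divergence of $X$ has mean $H\overline{\langle X,\xi\rangle}=O(\sqrt n\,\bar\varepsilon)$. It equals
$$\sum_i\Big(\langle e_i\partial_i\zeta,y\rangle+\langle e_i\zeta,(\partial_i\xi')\psi\rangle+\langle e_i\zeta,\xi'\partial_i\psi\rangle\Big).$$
Substitute $\partial_i\zeta=r_i-2e_i\zeta$. The first sum becomes $n\langle\zeta,y\rangle=-n|\psi|^2$, up to a negligible function. The third sum is negligible, because $\sum_i|\xi'e_i\zeta|^2\le\varepsilon$ and $|\nabla\psi|\le|\nabla\xi'|+\sqrt{V\varepsilon}$.

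The second sum therefore has mean $n\overline{|\psi|^2}+o(n)\mathcal E$, and the two main terms in (20) cancel.

By its choice, $b$ is an eigenvector of $\overline{\xi^2}$. Hence $\bar\psi=\pi\overline{\xi^2}\,b=0$, and (5) gives
$$\overline{V|\psi|^2}\le\overline{|\nabla\psi|^2}=o(n)\,\mathcal E .$$
Together with (17) and (18), this proves the lemma. ∎
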